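\documentclass{amsart}
\usepackage[parfill]{parskip}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{introA}{Theorem \ref{partition-thm}}
\newtheorem*{introB}{Theorem \ref{wa-thm}}
\newtheorem*{introC}{Corollary \ref{com-cor}}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Sch}[1]{\left\|#1\right\|_{S}}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\err}{err}

\title{Property A and weak amenability for walls of finite VC-dimension}
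\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Property A; weak amenability; spaces with walls; VC-dimension; mediangle graphs; complexes of oriented matroids}
\subjclass[2020]{20F65; 43A22; 51F30; 52C40}

\begin{document}

\begin{abstract}
We show that a space with measured walls of VC-dimension $D$ has separation modulus $O(D)$, so that its subspaces of bounded geometry have property A. We also show that a group acting properly on a space with walls of finite VC-dimension is weakly amenable with constant $1$. No bound on the number of pairwise crossing walls is needed. It follows that groups acting properly on bipartite mediangle graphs or on complexes of oriented matroids, of bounded degree, are exact and weakly amenable.
\end{abstract}

\maketitle

\section*{Introduction}

A space with walls is a set equipped with a family of bipartitions, in which the distance between two points is the number of bipartitions separating them. Trees, Coxeter groups and CAT(0) cube complexes all have this structure. A proper action on a space with walls makes a group a-T-menable, but the stronger finite approximation properties need some finiteness hypothesis on the walls. There are wall spaces of bounded geometry without Yu's property A \cite{AGS}, and the group $\Z/2\wr F_2$ acts properly on a space with walls \cite{CSV} although it is not weakly amenable \cite{OP}.

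The standard hypothesis is a bound on the number of pairwise crossing walls, which says that the dual cube complex is finite dimensional. Such a complex has property A by Brodzki, Campbell, Guentner, Niblo and Wright \cite{BCGNW}, and finite asymptotic dimension by Wright \cite{W}. A group acting properly on it is weakly amenable with constant $1$, by Guentner and Higson \cite{GH} and by Mizuta \cite{M}. For Coxeter groups see also \cite{DJ,J,V}.

Many wall spaces which are plainly finite dimensional do not satisfy this hypothesis: any number of lines in the plane can cross pairwise. The difficulty arises in particular for the mediangle graphs of Genevois \cite{G}, which were introduced as a common setting for the theories of cube complexes and of Coxeter groups. Chepoi, Genevois and Knauer \cite{CGK} proved that mediangle graphs support contractible cell complexes, and that the bipartite ones are tope graphs of finitary complexes of oriented matroids (COMs). The degree of such a graph does not control the crossings, as one sees from a cycle of length $2n$. To our knowledge it has remained open whether groups acting geometrically on these graphs are exact, or weakly amenable.

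We settle both problems by replacing pairwise crossing with independence. A family of $n$ walls is \emph{independent} if all $2^n$ choices of sides are realised by points, and the \emph{VC-dimension} is the largest size of an independent family. For a CAT(0) cube complex this is the usual dimension. For lines in the plane it is $2$. Our first result is geometric.

\begin{introA}
Let $X$ be a space with measured walls of VC-dimension at most $D$. For every $\Delta>0$, every finite subset of $X$ has a random partition into sets of diameter at most $\Delta$ which separates any two points $x,y$ with probability at most $56D\,d(x,y)/\Delta$. Consequently every discrete metric space of bounded geometry which embeds coarsely in $X$ has property A.
\end{introA}

In other words the \emph{separation modulus} of $X$ is at most $56D$. The linear dependence on $D$ is optimal. Bounds on this modulus are usually derived from Nagata dimension \cite{NS}, but that is impossible here: Example \ref{ramsey} has VC-dimension $2$ and infinite asymptotic dimension. Our second result is analytic.

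\begin{introB}
Let $G$ be a countable group acting properly on a space with walls of finite VC-dimension. Then $G$ is weakly amenable with constant $1$. The same holds for measured walls, provided that an orbit has at most exponential growth.
\end{introB}

This contains the theorem of Guentner--Higson and Mizuta. It also covers, with the same proof, discrete groups of isometries of real hyperbolic space \cite{dCH}. For the graphs above we obtain:

\begin{introC}
Let $\Gamma$ be a graph of bounded degree which is a bipartite mediangle graph or, more generally, the tope graph of a finitary COM. Then $\Gamma$ has property A, and every countable group acting properly on $\Gamma$ is exact and weakly amenable with constant $1$.
\end{introC}

We do not treat mediangle graphs containing triangles, and we do not determine whether the graphs in the corollary have finite asymptotic dimension.

\medskip

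Both theorems come from one construction. We keep a sparse random set of walls, forget the others, and show that each fibre of the resulting quotient has a centre which is likely to be close to any prescribed point. The centre need not belong to $X$; it lies in the ambient $\ell^1$ cube. Wright's proof in \cite{W} also passes to a quotient by forgetting hyperplanes and then interpolates in this cube, but there the fibres are uniformly bounded. Our fibres may be unbounded, and we locate their centres with tools from learning theory. These are the one-inclusion predictor of Haussler, Littlestone and Warmuth \cite{HLW}, and the forward and backward martingale argument by which Aden-Ali, Cherapanamjeri, Shetty and Zhivotovskiy \cite{ACSZ} obtain high probability bounds from it.

Section \ref{sec:prelim} fixes terminology. In section \ref{sec:centres} we construct the centres and bound an exponential moment of the distance to them. Section \ref{sec:partitions} uses only the first moment, and produces the random partitions. In section \ref{sec:wa} we use the full estimate to bound the Schur norm of $e^{-zd}$ for $z$ in a sector, and deduce weak amenability by analytic continuation.

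\section{Preliminaries}
\label{sec:prelim}

We use the following concrete description of walls.

\begin{defn}
A \emph{space with measured walls} consists of a set $X$, a measure space $(\Omega,\mu)$, and measurable sets $A_x\subseteq\Omega$ for $x\in X$, such that
$$d(x,y)=\mu(A_x\triangle A_y)$$
is always finite. If $\mu$ is counting measure we speak of a \emph{space with walls}.
\end{defn}

Each $\omega\in\Omega$ is a wall, whose sides are $\{x:\omega\in A_x\}$ and its complement. The function $d$ is a pseudo-metric. Group actions on $X$ are only required to preserve $d$. An action of $G$ is \emph{proper} if $\{g: d(x_0,gx_0)\leq R\}$ is finite for every $R$, where $x_0$ is a basepoint. The orbit has \emph{at most exponential growth} if these sets have at most $Ce^{CR}$ elements for some constant $C$.

\begin{defn}
A finite set $I\subseteq \Omega$ is \emph{independent} if every subset of $I$ has the form $A_x\cap I$. The \emph{VC-dimension} of $X$ is the supremum of the cardinalities of independent sets.
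\end{defn}

Independent walls cross pairwise, so a CAT(0) cube complex of dimension $D$ has VC-dimension at most $D$. Any family of affine hyperplanes in $\R^n$ has VC-dimension at most $n$, since $n+1$ hyperplanes cannot realise $2^{n+1}$ sign patterns. By the Klein model the same is true of hyperbolic $n$-space with its Crofton measure. Throughout, $D\geq 1$ denotes an integer upper bound for the VC-dimension.

Our estimates will be uniform over finite subsets of $X$, and these have a simple model.

\begin{lemma}
\label{finite-model}
Let $F\subseteq X$ be finite. There are a finite set $H$, weights $\mu_h\in(0,\infty)$ for $h\in H$, and a map $x\mapsto (x_h)$ from $F$ to $\{0,1\}^H$ whose image has VC-dimension at most $D$, such that
$$d(x,y)=\sum_{h\in H}\mu_h|x_h-y_h| .$$
\end{lemma}

\begin{proof}
Divide $\Omega$ into finitely many measurable classes according to the set $\{x\in F:\omega\in A_x\}$. Discard the null classes and those which separate no two points of $F$. Each remaining class lies in some $A_x\triangle A_y$, so has finite measure. Let $H$ contain one wall from each of these classes, weighted by the measure of its class, and put $x_h=1$ when $h\in A_x$.
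\end{proof}

We write $\|\cdot\|_1$ and $\|\cdot\|_2$ for the norms of $\ell^1(H,\mu)$ and $\ell^2(H,\mu)$. For points of the model we have $d(x,y)=\|x-y\|_1=\|x-y\|_2^2$.

\medskip

We shall use Tu's criterion \cite{Tu} for property A. A discrete metric space $Y$ of bounded geometry has property A if and only if, for all $R,\varepsilon>0$, there are $S>0$ and a positive definite kernel $k$ on $Y$ with $k(y,y)=1$, such that $|1-k(y,y')|\leq\varepsilon$ when $d(y,y')\leq R$, and $k(y,y')=0$ when $d(y,y')>S$. A countable group is exact if and only if it has property A \cite{BO}.

The \emph{Schur norm} $\Sch{k}$ of a kernel $k:X\times X\to\C$ is the infimum of
$$\sup_x\|\xi_x\|\,\sup_y\|\eta_y\|$$
over all factorisations $k(x,y)=\langle\xi_x,\eta_y\rangle$ through a Hilbert space. It is a complete norm, it dominates the supremum norm, and it is the supremum of the Schur norms of the restrictions of $k$ to finite subsets. In particular its closed balls are closed under pointwise limits.

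For a function $\varphi$ on a group $G$, let $\|\varphi\|_{B_2}$ be the Schur norm of $(g,h)\mapsto\varphi(g^{-1}h)$. The functions for which this is finite form a Banach space $B_2(G)$. The group is \emph{weakly amenable with constant $1$} if there is a net of finitely supported functions $\varphi_i$ converging pointwise to $1$ with $\limsup\|\varphi_i\|_{B_2}\leq 1$. All of this can be found in \cite[Chapter 12 and Appendix D]{BO}.

\section{The centring theorem}
\label{sec:centres}

In this section $H$ is a finite set with positive weights $\mu_h$, and $X\subseteq\{0,1\}^H$ has VC-dimension at most $D$. For $J\subseteq H$ let $X_J\subseteq\{0,1\}^J$ be the set of restrictions $x|_J$. We make $X_J$ a graph by joining two points when they differ in exactly one coordinate. The VC-dimension enters the argument only through the following result.

\begin{lemma}[{\cite{HLW}, \cite{H}}]
\label{orientation}
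If $Y\subseteq\{0,1\}^J$ has VC-dimension at most $D$, then the edges of the subgraph of the cube induced on $Y$ can be oriented so that every vertex has out-degree at most $D$.
\end{lemma}

Fix such an orientation of $X_J$ for every $J\subseteq H$. For $x\in X$ let $\Out_x(J)$ be the set of $h\in J$ such that an edge in direction $h$ points out of $x|_J$. Thus $|\Out_x(J)|\leq D$.

\begin{defn}
For $J\subseteq H$ and $x\in X$, the \emph{prediction} $p(J,x)\in\{0,1\}^H$ is defined as follows. It agrees with $x$ on $J$. For $h\notin J$, the point $x|_J$ has one or two extensions in $X_{J\cup\{h\}}$. If there is one, we take its $h$-coordinate. If there are two then they span an edge, and we take the $h$-coordinate of the head of that edge.
\end{defn}

The prediction depends on $x$ only through $x|_J$. It is wrong at $h$ exactly when $h\notin J$ and $h\in\Out_x(J\cup\{h\})$. Hence its error is
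\begin{equation}
\label{error}
\err_x(J):=\|x-p(J,x)\|_1=\sum_{\substack{h\notin J\\ h\in\Out_x(J\cup\{h\})}}\mu_h .
\end{equation}

We will let $J$ grow at random and count the wrong predictions. For this we recall a standard identity.

\begin{lemma}
\label{counting}
Consider a Markov chain on a finite set, over a compact time interval, with continuous time-dependent rates. Mark some of its transitions. Let $M$ be the number of marked jumps, and let $q(s)$ be the total rate of marked transitions out of the state occupied at time $s$. Then for every $a>0$,
$$\E\left[a^{M}\exp\Big((1-a)\int q(s)\,ds\Big)\right]=1 .$$
\end{lemma}

\begin{proof}
Let $Z_s$ be the same expression, formed from the jumps and the integral up to time $s$. Marked jumps occur at rate $q(s)$ and multiply $Z_s$ by $a$, while between marked jumps $Z_s'=(1-a)q(s)Z_s$. The two contributions to the derivative of $\E Z_s$ cancel.
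\end{proof}

\begin{thm}[Centring Theorem]
\label{centring}
For every $t>0$ there are a random equivalence relation $\sim$ on $X$, and random points $c_x\in[0,1]^H$ for $x\in X$, such that
\begin{enumerate}
\item $\Prob(x\sim y)=e^{-td(x,y)}$ for all $x,y\in X$;
\item $c_x=c_y$ whenever $x\sim y$;
\item $\E\exp\big(\tfrac t8\|x-c_x\|_1\big)\leq 2^{D/2}$ for all $x\in X$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $T_h$, $h\in H$, be independent exponential variables of rate $\mu_h$, and put $J_s=\{h:T_h\leq s\}$. Declare $x\sim y$ when $x|_{J_t}=y|_{J_t}$. This happens if and only if $T_h>t$ for every $h$ separating $x$ from $y$, which gives (1). Define
$$c_x=\frac 2t\int_{t/2}^{t}p(J_s,x)\,ds .$$
If $x\sim y$ then $x$ and $y$ agree on $J_s$ for all $s\leq t$, which gives (2).

To prove (3), fix $x$ and put $L=\int_{t/2}^t\err_x(J_s)\,ds$, so that $\|x-c_x\|_1\leq 2L/t$. Let $M$ be the number of $h$ for which $t/2<T_h\leq t$ and $h\in \Out_x(J_{T_h})$. We apply Lemma \ref{counting} to $M$ twice, once in each direction of time.

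Run forwards over $[t/2,t]$, the process $J_s$ is a Markov chain which jumps from $J$ to $J\cup\{h\}$ at rate $\mu_h$ for each $h\notin J$. The jump is counted by $M$ when $h\in\Out_x(J\cup\{h\})$. By \eqref{error} the rate of such jumps is $\err_x(J_s)$. Taking $a=\frac12$ we obtain
\begin{equation}
\label{forward}
\E\left[2^{-M}e^{L/2}\right]=1 .
\end{equation}

Run backwards from $t$ to $t/2$, the process is again a Markov chain. At time $s$ it jumps from $J$ to $J\setminus\{h\}$, for each $h\in J$, at a rate equal to the density of $T_h$ at $s$ divided by $\Prob(T_h\leq s)$. This rate is
$$\frac{\mu_he^{-\mu_hs}}{1-e^{-\mu_hs}}=\frac{\mu_h}{e^{\mu_hs}-1}\leq\frac1s .$$
Now the jump is counted by $M$ when $h\in\Out_x(J)$, and there are at most $D$ such $h$. The rate of counted jumps is therefore at most $D/s$, and its integral over $[t/2,t]$ is at most $D\log 2$. Taking $a=2$ we obtain
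\begin{equation}
\label{backward}
\E\left[2^{M}\right]\leq 2^D .
\end{equation}

By \eqref{forward}, \eqref{backward} and the Cauchy--Schwarz inequality,
$$\E\,e^{L/4}\leq \E\left[2^{-M}e^{L/2}\right]^{1/2}\E\left[2^M\right]^{1/2}\leq 2^{D/2}.$$
Since $\frac t8\|x-c_x\|_1\leq L/4$, this proves (3).
\end{proof}

The bound involves neither the number of walls nor their total weight. This is what allows us to apply it to arbitrarily large finite subsets of an infinite space.

\section{Random partitions}
\label{sec:partitions}

The classes of $\sim$ need not have small diameter. We remedy this by retaining only the points near each centre, and repeating the experiment for the points left over. The use of a random radius for this purpose is familiar from \cite{CKR,LN}.

\begin{thm}
\label{partition-thm}
Let $X$ be a space with measured walls of VC-dimension at most $D$. For every $\Delta>0$, every finite subset of $X$ has a random partition into sets of diameter at most $\Delta$ which separates any two points $x,y$ with probability at most $56D\,d(x,y)/\Delta$. Consequently every discrete metric space of bounded geometry which embeds coarsely in $X$ has property A.
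\end{thm}

\begin{proof}
Let $F\subseteq X$ be finite, and pass to the model of Lemma \ref{finite-model}. A \emph{round} consists of a sample of $\sim$ and $(c_x)$ from Theorem \ref{centring}, with $t=24D/\Delta$, together with an independent radius $r$ uniform in $[\Delta/4,\Delta/2]$. A point $x$ is \emph{captured} in the round if $\|x-c_x\|_1\leq r$. A \emph{cluster} is the set of captured points in a class of $\sim$. Each cluster lies in an $\ell^1$ ball of radius $r$, so has diameter at most $\Delta$.

Jensen's inequality and Theorem \ref{centring}(3) give $\E\|x-c_x\|_1\leq 4D\log 2/t<3D/t$. By Markov's inequality, $x$ fails to be captured with probability at most $12D/(t\Delta)=\frac12$.

Say that a round \emph{splits} $x$ and $y$ if it captures at least one of them but does not put both in one cluster. For this to happen, either $x\not\sim y$, or else $c_x=c_y$ and $r$ lies between $\|x-c_x\|_1$ and $\|y-c_x\|_1$. These two numbers differ by at most $d(x,y)$. A round therefore splits $x$ and $y$ with probability at most
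$$\Big(t+\frac4\Delta\Big)d(x,y)\leq \frac{28D}{\Delta}\,d(x,y).$$

Perform a sequence of independent rounds. Almost surely every point is eventually captured. Label each point by the first round in which this happens and by its cluster in that round, and partition $F$ according to the labels. The parts have diameter at most $\Delta$. Two points $x,y$ receive different labels precisely when the first round to capture either of them splits them. A round captures at least one of them with probability at least $\frac12$, so this event has probability at most $56D\,d(x,y)/\Delta$.

For the last assertion, let $k_F(x,y)$ be the probability that $x$ and $y$ lie in the same part. This is a positive definite kernel on $F$ with values in $[0,1]$. Taking a pointwise cluster point as $F$ exhausts $X$, we obtain a positive definite kernel $k$ on $X$ such that
$$0\leq 1-k(x,y)\leq 56D\,d(x,y)/\Delta,\qquad k(x,y)=0\ \text{ if } d(x,y)>\Delta .$$
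The pullbacks of these kernels under a coarse embedding satisfy Tu's criterion as $\Delta\to\infty$.
\end{proof}

\begin{rmk}
The space $\R^D$, with its coordinate hyperplanes and their translates as walls, has VC-dimension $D$ and carries the $\ell^1$ metric. Its separation modulus is of order $D$ by \cite{CCGGP}. The bound in the theorem is thus sharp up to the absolute constant.
\end{rmk}

One might hope to strengthen property A to finite asymptotic dimension, as in \cite{W}. In general this is impossible. Other spaces with finite separation modulus and infinite Nagata dimension were recently constructed by Aliaga and Medina \cite{AM}.

\begin{ex}
\label{ramsey}
For each even $n\geq 2$, Ramsey's theorem provides $N_n$ such that every $n$-colouring of the $n$-subsets of $\{1,\dots,N_n\}$ has a homogeneous set of size $2n$. Let $X_n$ be the set of strictly increasing words of length $n$ in these letters. Let $\Omega_n$ be the set of strictly increasing words whose length lies in $(n/2,n]$, each given mass $1/n$. For $x\in X_n$, let $A_x\subseteq\Omega_n$ consist of the blocks of consecutive letters of $x$ of length greater than $n/2$. Let $X$ and $\Omega$ be the disjoint unions of the $X_n$ and of the $\Omega_n$.

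The VC-dimension of $X$ is at most $2$. Indeed, three independent walls would be blocks of a single word $x\in X_n$. They all contain the middle letters of $x$, so one of them, say $w$, lies within the union of the other two, $u$ and $v$. A word has no repeated letters, so any word having $u$ and $v$ as blocks also has their union as a block, and hence has $w$ as a block. This contradicts independence.

The words $a_1\dots a_n$ and $a_2\dots a_{n+1}$ are at distance $1$, whereas two words of $X_n$ with no common letter are at distance $(n+2)/4$. Suppose that $X$ is coloured with $q$ colours, and take $n\geq q$. If $a_1<\dots<a_{2n}$ is homogeneous, then the words $a_{i+1}\dots a_{i+n}$ for $0\leq i\leq n$ form a monochromatic chain with steps of length $1$, whose ends are at distance $(n+2)/4$. As $n$ is arbitrary, $X$ has infinite asymptotic dimension.
\end{ex}

\section{Weak amenability}
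\label{sec:wa}

For real $t>0$ the kernel $e^{-td}$ is positive definite, by Theorem \ref{centring}(1), and so has Schur norm $1$. This much holds for all spaces with measured walls. Finite VC-dimension lets us move $t$ off the real axis.

\begin{prop}
\label{sector}
Let $X$ be a space with measured walls of VC-dimension at most $D$. If $z=t+i\theta$ with $t>0$ and $|\theta|\leq t/16$, then $\Sch{e^{-zd}}\leq 2^{D/2}$.
\end{prop}

\begin{proof}
It suffices to treat finite subsets, so we work in the model of Lemma \ref{finite-model}. Let $\mathcal F$ be the Hilbert sum of the tensor powers of $\ell^2(H,\mu)$, and choose $\sigma\in\C$ with $\sigma^2=2i\theta$. For a real vector $a$ define
$$\Phi(a)=e^{-i\theta\|a\|_2^2}\bigoplus_{n\geq0}\frac{\sigma^n a^{\otimes n}}{\sqrt{n!}}\in\mathcal F,$$
and let $\overline{\Phi(a)}$ be its complex conjugate. For real $a,b$ we have
$$\big\langle\Phi(a),\overline{\Phi(b)}\big\rangle=e^{-i\theta\|a\|_2^2-i\theta\|b\|_2^2+2i\theta\langle a,b\rangle}=e^{-i\theta\|a-b\|_2^2},\qquad \|\Phi(a)\|^2=e^{2|\theta|\|a\|_2^2}.$$

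Apply Theorem \ref{centring} with parameter $t$. Write $[x]$ for the class of $x$, regarded as a subset of the model, and let $\delta_{[x]}$ be the corresponding basis vector in the $\ell^2$ space of the set of all subsets. Consider the random vectors
$$\xi_x=\delta_{[x]}\otimes\Phi(x-c_x),\qquad \eta_y=\delta_{[y]}\otimes\overline{\Phi(y-c_y)} .$$
They are orthogonal unless $x\sim y$. If $x\sim y$ then $c_x=c_y$, so their inner product is $e^{-i\theta\|x-y\|_2^2}=e^{-i\theta d(x,y)}$. Hence
$$\E\langle\xi_x,\eta_y\rangle=\Prob(x\sim y)\,e^{-i\theta d(x,y)}=e^{-zd(x,y)} .$$
This is a factorisation of $e^{-zd}$ through the Hilbert space of square-integrable random vectors.

Each coordinate of $x-c_x$ has absolute value at most $1$, so $\|x-c_x\|_2^2\leq\|x-c_x\|_1$. Since $2|\theta|\leq t/8$, it follows that
$$\E\|\xi_x\|^2\leq\E\exp\big(\tfrac t8\|x-c_x\|_1\big)\leq 2^{D/2}.$$
The same bound holds for $\eta_y$, and the proposition follows.
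\end{proof}

When distances are integers the kernel $e^{-zd}$ is periodic in $\theta$, and for large $t$ the sector contains a whole period. This gives a bound for spheres.

\begin{lemma}
\label{spheres}
If moreover $d$ takes integer values, then $\Sch{\one_{\{d=k\}}}\leq 2^{D/2}e^{16\pi k}$ for every integer $k\geq 0$.
\end{lemma}

\begin{proof}
With $t=16\pi$ we have, pointwise on $X\times X$,
$$\one_{\{d=k\}}=\frac1{2\pi}\int_{-\pi}^{\pi}e^{(t+i\theta)k}\,e^{-(t+i\theta)d}\,d\theta .$$
Proposition \ref{sector} applies to every $\theta$ in this range, so each Riemann sum satisfies the stated bound. The bound passes to the pointwise limit.
\end{proof}

We can now conclude by analytic continuation, in the manner of \cite{V,GH}.

\begin{thm}
\label{wa-thm}
Let $G$ be a countable group acting properly on a space with walls of finite VC-dimension. Then $G$ is weakly amenable with constant $1$. The same holds for measured walls, provided that an orbit has at most exponential growth.
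\end{thm}

\begin{proof}
Put $\ell(g)=d(x_0,gx_0)$ and $\varphi_z=e^{-z\ell}$. Then $\varphi_z(g^{-1}h)=e^{-zd(gx_0,hx_0)}$. By Proposition \ref{sector} we have $\|\varphi_z\|_{B_2}\leq 2^{D/2}$ throughout the connected open set
$$\Sigma=\{t+i\theta: |\theta|<t/16\}.$$

The map $z\mapsto\varphi_z$ is holomorphic from $\Sigma$ to $B_2(G)$. To see this, take a closed disc in $\Sigma$ of radius $r$. The $n$th Taylor coefficient at its centre is given pointwise on $G$ by the Cauchy integral, so has norm at most $2^{D/2}r^{-n}$. The Taylor series therefore converges in norm in the interior of the disc.

Let $B_0\subseteq B_2(G)$ be the norm closure of the finitely supported functions. We claim that $\varphi_t\in B_0$ for all large real $t$. In the case of a space with walls, $\ell$ takes integer values and
$$\varphi_t=\sum_{k\geq 0}e^{-tk}\,\one_{\{\ell=k\}} .$$
Each term is finitely supported because the action is proper, and by Lemma \ref{spheres} the series converges in norm for $t>16\pi$. In the case of an orbit of at most exponential growth, $\varphi_t\in\ell^1(G)$ for large $t$. Point masses have norm $1$ in $B_2(G)$, so again $\varphi_t\in B_0$.

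The composition $\Sigma\to B_2(G)\to B_2(G)/B_0$ is holomorphic and vanishes on a half-line, so it vanishes identically. Thus $\varphi_t\in B_0$ for every $t>0$. These functions have norm $1$ and converge pointwise to $1$ as $t\to0$. Choosing finitely supported $\psi_n$ with $\|\psi_n-\varphi_{1/n}\|_{B_2}\leq 1/n$, we obtain the required sequence.
\end{proof}

\medskip

It remains to apply the theorems to complexes of oriented matroids, for which we follow \cite{BCK}. For sign vectors $U,V\in\{+,-,0\}^E$ on a finite set $E$, the composition $U\circ V$ agrees with $U$ where $U$ is non-zero and with $V$ elsewhere. A \emph{COM} is a non-empty set $\cL$ of sign vectors such that, for all $U,V\in\cL$,
\begin{enumerate}
\item $U\circ(-V)\in\cL$;
\item if $U_e=-V_e\neq0$, then some $W\in\cL$ has $W_e=0$ and agrees with $U\circ V$ at every coordinate where $U$ and $V$ do not have opposite signs.
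\end{enumerate}
Such a set is closed under composition, and a COM containing the zero vector is the set of covectors of an oriented matroid. As usual we take $\cL$ to be simple. Its \emph{topes} are its vectors with no zero coordinate. They span an isometric subgraph of the cube $\{+,-\}^E$, called the \emph{tope graph}.

A possibly infinite isometric subgraph $\Gamma$ of a cube is the tope graph of a \emph{finitary COM} if its finite convex subgraphs are tope graphs of COMs. The coordinates of the cube make $\Gamma$ a space with walls, whose wall distance is the graph distance. Every bipartite mediangle graph is of this kind \cite[Theorem 2]{CGK}.

The next lemma is essentially the description of the VC-dimension of a COM by the ranks of its faces, due to Chepoi, Knauer and Philibert \cite{CKP}. We include the short argument.

\begin{lemma}
\label{com-vc}
The VC-dimension of the tope graph of a finitary COM is at most its maximal degree.
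\end{lemma}

\begin{proof}
Let $I$ be an independent set of walls. Choose finitely many vertices realising all patterns on $I$. Only finitely many coordinates vary on these vertices, so their convex hull is finite. We may therefore assume that the graph is the tope graph of a COM $\cL$.

Every vector in $\{+,-,0\}^I$ is the restriction of an element of $\cL$. This follows by induction on the number of zeros: given a zero at $e$, take elements of $\cL$ realising the two vectors obtained by changing it to $+$ and to $-$, and apply (2).

In particular some $U\in\cL$ vanishes on $I$. Let $Z\supseteq I$ be its zero set. The restriction of $\cL$ to $Z$ is a simple COM containing the zero vector, hence an oriented matroid. Its rank is at least $|I|$, since all sign vectors occur on $I$. Each of its topes is the restriction of a tope of $\cL$ of the form $U\circ T$, and this embeds its tope graph in that of $\cL$. Finally, every tope of a simple oriented matroid of rank $k$ is adjacent to at least $k$ other topes \cite[Chapter 4]{OM}. So some vertex has degree at least $|I|$.
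\end{proof}

\begin{cor}
\label{com-cor}
Let $\Gamma$ be a graph of bounded degree which is a bipartite mediangle graph or, more generally, the tope graph of a finitary COM. Then $\Gamma$ has property A, and every countable group acting properly on $\Gamma$ is exact and weakly amenable with constant $1$.
\end{cor}

\begin{proof}
By Lemma \ref{com-vc}, $\Gamma$ is a space with walls of finite VC-dimension. It has bounded geometry, so Theorem \ref{partition-thm} gives property A. A group acting properly on $\Gamma$ embeds coarsely in it by an orbit map, and is therefore exact by the same theorem. Weak amenability follows from Theorem \ref{wa-thm}.
\end{proof}

\end{document}
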